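# The diameter of Ramanujan complexes is below the spectral bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spectrum of a Ramanujan complex shows that its diameter is at most twice the lower bound given by volume growth. We prove that for the complexes of Lubotzky, Samuels and Vishne over a large finite field, the factor 2 can be lowered in every dimension at least two. For triangle complexes we obtain $7/4+\varepsilon$, and show that no constant below $5/4$ is possible. The main tool is a pointwise estimate for Hecke operators which saves a power of the number of vertices over the Ramanujan bound.

## 1. Introduction

A Ramanujan graph is a regular graph whose nontrivial spectrum lies in that of its covering tree. One of the first consequences concerns distances. A $(q+1)$-regular Ramanujan graph on $n$ vertices has diameter at most $2\log_q n+O(1)$ [LPS88], twice the bound forced by the growth of the tree. For the arithmetic examples the true factor is expected to be $4/3$. Sardari [Sar19] showed that it cannot be smaller, and Sardari and Zargar [SZ20] derived the upper bound $4/3+\varepsilon$ for Morgenstern's graphs from a twisted Linnik–Selberg conjecture.

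Ramanujan complexes are the corresponding quotients of the Bruhat–Tits building $\mathcal B$ of $PGL_d$, which has dimension $d-1$. Their spectrum has been used to prove isoperimetric inequalities, pseudo-randomness and large chromatic number [GP19, EGL15], and cutoff for random walks [LLP20, CP22]. For distances it again gives a factor 2. If the residue field has size $q$, a ball of radius $R$ in $\mathcal B$ has $q^{\lfloor d^2/4\rfloor R+O(\log R)}$ vertices. For a quotient $X$ with $|X|$ vertices, put

$$L(X)=\frac{\log_q|X|}{\lfloor d^2/4\rfloor}.$$

Counting gives $\operatorname{diam}X\ge(1-o(1))L(X)$, and the Ramanujan property gives $\operatorname{diam}X\le(2+o(1))L(X)$ (cf. [Kam17, LLP20]). To our knowledge, no better upper bound appears in the literature for $d\ge3$.

In this paper we show that the explicit complexes $X_{d,q,g}$ of [LSV05b] do better than their spectrum predicts. They are indexed by polynomials $g\in\mathbb F_q[t]$, and are defined in §2.1. With $\varphi$ denoting Euler's function, let

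$$\theta_d=\frac{2\varphi(d)}{(d-1)(d^2-1)},$$

so that $\theta_d=2/(d^2-1)$ for prime $d$.

**Theorem 1.1.** *For every $d\ge3$ there is a constant $C$ such that, for all $q\ge C$ prime to $d$ and all $g$, the complex $X=X_{d,q,g}$ satisfies*

$$\operatorname{diam}X\le\Big(2-\theta_d+\frac{C}{\log q}\Big)L(X)+C.$$

*In particular, Ramanujan triangle complexes in this family have diameter at most $(\frac74+\frac C{\log q})L(X)+C$.*

Here $q$ is fixed while $|X|\to\infty$, so these are families of bounded degree. The counting bound is not the truth either.

**Theorem 1.2.** *Let $q\ge19$ and $q\equiv1\pmod d$. If $g$ is irreducible and $X=X_{d,q,g}$ is $d$-partite, then $\operatorname{diam}X\ge\frac{d^2}{d^2-1}L(X)$. For $d=3$ one has $\operatorname{diam}X\ge\frac54L(X)$.*

The second theorem adapts the argument of [Sar19, SZ20]. We do not determine the exact exponent, and the upper bound needs $q$ to be large.

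Theorem 1.1 follows from an estimate for the kernels of all spherical Hecke operators. Loosely, at vertices which are not too close to each other, the Ramanujan bound on the kernel can be improved by a factor of about $|X|^{\theta_d/2}$. The precise statement is Theorem 2.2.

The kernel counts points in the fibers of a morphism of varieties. The Ramanujan property bounds the weights of the perverse sheaves involved, but a perverse sheaf can have large stalks at special points. To exclude this, we find many directions in which the morphism is locally trivial, even at infinity. An obstruction to triviality is a matrix of polynomials, and we choose the directions so that this matrix generates a totally ramified extension at the place defining the building. Such a matrix has no invariant subspace, which rules out obstructions at infinity. It also fixes only a bounded part of the building, so any other obstruction produces a short path.

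Several ingredients are borrowed. Sawin used vanishing cycles for uniform point counts [Saw21a], and singular support to bound values of automorphic forms [Saw21b]. The compactification is that of Drinfeld, Lafforgue and Vinberg [Laf98, Vin95], whose local acyclicity was studied by Schieder [Sch16]. Lemma 3.2(2) is the standard description of lattices fixed by a homogeneous element [LS91]. For the split group $SL_n(\mathbb Z)$, the analogous lifting problem was solved by Kamber and Varjú [KV23] by elementary constructions, which are not available in a division algebra.

## 2. Lattices and Hecke operators

We recall the construction of the complexes, and refer to [CS98, LSV05a, LSV05b] for details. Throughout, $d\ge3$, $k=\mathbb F_q$ with $\gcd(q,d)=1$, and $k_j=\mathbb F_{q^j}$. The letter $C$ denotes constants which depend only on $d$.

### 2.1. The Cartwright–Steger lattice

Let $k_d[\tau]$ be the skew polynomial ring with $\tau a=a^q\tau$. Its center is $k[t]$, where $t=\tau^d$. Its ring of fractions is a division algebra of degree $d$ over $k(t)$, ramified at $0$ and $\infty$. We write $\det$ and $\operatorname{tr}$ for the reduced norm and trace. The rings $k_d[\tau]$ and $k_d[\tau^{-1}]$ glue to a sheaf of orders $\mathcal A$ on $\mathbb P^1$, whose global sections are $k_d$.

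Let $p$ be the point $t=1$, and $\pi=1-t$. The algebra splits at $p$, so its units act on the building $\mathcal B$ of $PGL_d(k(\!(\pi)\!))$. Let $o$ be the vertex determined by $\mathcal A$. Let $T$ be the norm one torus of $k_d/k$. Modulo the center, the elements $1-\alpha\tau$ with $\alpha\in T(k)$ generate a group $\Gamma$ which acts simply transitively on the vertices of $\mathcal B$. Its type-preserving subgroup is

$$\Gamma^+=\{\gamma\in\mathcal A(\mathbb P^1\setminus p):\ \det\gamma=1,\ \gamma\equiv1 \bmod \tau\}.$$

Fix a monic $g\in k[t]$ of degree $D\ge2$, prime to $t(1-t)$. Let $\Gamma(g)$ be the kernel of the reduction $\Gamma\to PGL_d(k[t]/g)$, and put

$$X=X_{d,q,g}=\Gamma(g)\backslash\mathcal B .$$

Distances are measured in the one-skeleton, on which $\Gamma/\Gamma(g)$ acts vertex-transitively. Let $X^+$ be the image of $\Gamma^+o$. Every vertex of $X$ lies in $X^+$ or is adjacent to it. By strong approximation $X^+=SL_d(k[t]/g)/Z$, where $Z$ is the group of $d$-th roots of unity in $k[t]/g$. Since $|Z|\le d^D$,

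$$C^{-D}q^{(d^2-1)D}\le|X^+|\le q^{(d^2-1)D}.\tag{2.1}$$

### 2.2. The spectral bound

The *position* of $\gamma\in\Gamma^+$ is the sequence $\mu_1\ge\dots\ge\mu_d$, of sum zero, for which $\mu_1+\dots+\mu_i$ is the order of the pole of $\Lambda^i\gamma$ at $p$. Thus $\gamma$ and $\gamma^{-1}$ have poles of orders $\mu_1$ and $-\mu_d$, and the distance from $o$ to $\gamma o$ is $\mu_1-\mu_d$.

Fix integers $\lambda_1\ge\dots\ge\lambda_d$ of sum zero, and put

$$\ell_i=\lambda_1+\dots+\lambda_i,\qquad n_\lambda=\sum_{i<j}(\lambda_i-\lambda_j).$$

Let $B_\lambda$ be the set of $\gamma\in\Gamma^+$ such that $\Lambda^i\gamma$ has a pole of order at most $\ell_i$ for all $i$. It has at least $q^{n_\lambda}$ elements. For $x\in X^+$, let $\nu(x)$ be the number of $\gamma\in B_\lambda$ which reduce to $x$. The mean of $\nu$ is $\bar\nu=|B_\lambda|/|X^+|$.

The complex $X$ is Ramanujan. This is proved in [LSV05a, LSV05b] using [Laf02], and the Jacquet–Langlands correspondence assumed there is established in [BR17]. It means that on the orthogonal complement of the functions whose lifts depend only on the type of a vertex, the joint spectrum of the Hecke operators lies in their joint spectrum on $\ell^2(\mathcal B^0)$.

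**Lemma 2.1.** *One has $\sum_{x\in X^+}|\nu(x)-\bar\nu|^2\le c_\lambda q^{n_\lambda}$, where $c_\lambda$ does not depend on $q$.*

*Proof.* The function $\nu-\bar\nu$ on $X^+$ is obtained by applying the Hecke operator of $B_\lambda$ to $\delta_o-\mathbf 1_{X^+}/|X^+|$. The latter has norm at most one and lies in the complement just described. By Macdonald's formula [Mac95, Ch. V], the operator of a position $\mu$ has spectrum $q^{n_\mu/2}P_\mu(z;q^{-1})$ on $\ell^2(\mathcal B^0)$, where $P_\mu$ is a Hall–Littlewood polynomial and $|z_i|=1$. All positions in $B_\lambda$ satisfy $n_\mu\le n_\lambda$. ∎

### 2.3. A pointwise bound

Put

$$e=\min\Big(\Big\lfloor\frac{2D}{d-1}\Big\rfloor,\ D-2\Big),\qquad m=\varphi(d)\,e\ \ge\ \theta_d(d^2-1)D-2d.$$

**Theorem 2.2.** *If $x\in X^+$ is at distance greater than $2D$ from $o$, then for every $\lambda$,*

$$|\nu(x)-\bar\nu|\le C^{\lambda_1+D}\,q^{(n_\lambda+d-1-m)/2}.$$

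A few remarks are in order.

1. Lemma 2.1 gives the exponent $n_\lambda/2$, which leads to the factor 2 in the diameter. The gain is the term $m$.
2. The theorem holds for all $q$ prime to $d$. A large $q$ is needed only to absorb $C^{\lambda_1+D}$.
3. In the proof we first obtain the correct power of $q^j$ over extensions $k_j$, with uncontrolled constants. The uniform constant is recovered at the end from a bound on Betti numbers.

The proof occupies the next section.

## 3. Geometry of the Hecke kernel

### 3.1. The kernel as a point count

Let $\mathcal J\subset\mathcal A$ be the two-sided ideal generated by $g\tau$ on $\mathbb P^1\setminus\infty$, and equal to $\mathcal A$ near $\infty$. Let $H$ be the algebraic group over $k$ of elements of norm one in $\mathcal A/\mathcal J$. It is smooth and affine, and

$$H(k)=SL_d(k[t]/g)\times T(k).$$

Let $U$ be the affine $k$-variety of sections $\gamma$ of $\mathcal A$ over $\mathbb P^1\setminus p$ such that $\det\gamma=1$ and $\Lambda^i\gamma$ has a pole of order at most $\ell_i$ for all $i$. Thus $U(k)=T(k)B_\lambda$. Reduction modulo $\mathcal J$ is a morphism $u:U\to H$.

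Let $Z$ act on the first factor of $H$. For $h\in H(k_j)$, define

$$\nu_j(h)=\sum_{\zeta\in Z}\big|u^{-1}(\zeta h)(k_j)\big|,\qquad \bar\nu_j=\frac{|Z|\,|U(k_j)|}{|H(k_j)|}.$$

Then $\nu_1(x,1)=\nu(x)$ and $\bar\nu_1=\bar\nu$. Also $\nu_1(\alpha h)=\nu_1(h)$ for $\alpha\in T(k)$, embedded in both factors of $H(k)$.

Put $M=d\,\varphi(d)\,D!$. If $j\equiv1\pmod M$, extending scalars to $k_j$ yields the construction of §2.1 with $q^j$ in place of $q$, and with the same group $Z$. Lemma 2.1 therefore gives

$$\sum_{h\in H(k_j)}|\nu_j(h)-\bar\nu_j|^2=O\big(q^{j(n_\lambda+d-1)}\big)\qquad(j\equiv1\bmod M).\tag{3.1}$$

Here and below, $O(\cdot)$ and $o(\cdot)$ refer to $j\to\infty$ with all other data fixed.

Let $K$ be an algebraic closure of $k$. Call a norm one section $\gamma$ of $\mathcal A_K$ over $\mathbb P^1\setminus p$ *short* if both $\gamma$ and $\gamma^{-1}$ have poles of order at most $D$. Call $h\in H(k)$ *remote* if it is not the reduction of a short section defined over $k$. If $x$ is as in Theorem 2.2, then $(\zeta x,1)$ is remote for every $\zeta\in Z$.

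**Lemma 3.1.** *A remote $h$ is not the reduction of any short section over $K$.*

*Proof.* Suppose that two short sections reduce to $h$. Their difference, multiplied by $\pi^D/g$, is a global section of $\mathcal A_K$ which vanishes modulo $\tau$. It is therefore zero. So a short section reducing to $h$ is unique, hence Galois invariant. ∎

### 3.2. Elliptic directions

Until §3.5 we work over $K$. Send $a\in k_d$ to $\operatorname{diag}(a,a^q,\dots,a^{q^{d-1}})$, and $\tau$ to the matrix with ones above the diagonal and $t$ in the lower left corner. This identifies $\mathcal A_K$ with the sheaf of $d\times d$ matrices which are upper triangular at $0$ and lower triangular at $\infty$.

Let $\mathcal G$ be the group scheme over $\mathbb P^1$ of norm one elements of $\mathcal A_K$. It is smooth, and its Lie algebra is the sheaf $\mathfrak g$ of traceless elements. As $\mathfrak g\cong\mathcal O^{d-1}\oplus\mathcal O(-1)^{d^2-d}$, the canonical sheaf $\omega$ of $\mathbb P^1$ satisfies

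$$\operatorname{Hom}(\mathfrak g,\omega)=0.\tag{3.2}$$

The Lie algebra of $H$ is $\mathfrak h=\mathfrak g/(\mathfrak g\cap\mathcal J)$. A traceless polynomial matrix $\psi$ of degree at most $D-2$ defines a functional on $\mathfrak h$,

$$\langle\psi,\xi\rangle=\sum_{g(a)=0}\operatorname{Res}_{t=a}\operatorname{tr}(\psi\xi)\frac{dt}{g}.$$

This functional determines $\psi$, since the trace form on $\mathfrak{sl}_d$ is nondegenerate.

Let $\varpi^d=\pi$, and view $\varpi$ as a matrix acting on $K[\varpi]\cong K[t]^d$ in the basis $1,\varpi,\dots,\varpi^{d-1}$. Define

$$W=\operatorname{span}_K\{\varpi^v:\ 0<v<de,\ \gcd(v,d)=1\}.$$

This space has dimension $m$ and consists of traceless matrices of degree at most $e\le D-2$. We regard it as a subspace of $\mathfrak h^*$, with annihilator $W^\perp\subset\mathfrak h$.

**Lemma 3.2.** *Let $0\ne\psi\in W$.*

1. *$\psi$ preserves no proper nonzero subspace of $K(t)^d$.*
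2. *If $\gamma\in SL_d(K(t))$ and $\gamma\psi\gamma^{-1}$ is regular at $p$, then $\gamma$ and $\gamma^{-1}$ have poles of order at most $D$ at $p$.*

*Proof.* The $\varpi$-adic valuation $v$ of $\psi$ is prime to $d$. Hence $\psi$ generates the field $K(\!(\varpi)\!)$ over $K(\!(\pi)\!)$, which proves (1).

For (2), consider the $K[\![\pi]\!]$-lattice $\mathcal L=\gamma^{-1}K[\![\varpi]\!]$, which is stable under $\psi$. The set $\Delta\subset\mathbb Z$ of valuations of its nonzero elements is stable under adding $d$ and $v$. Since $\det\gamma=1$, the number of negative integers in $\Delta$ equals the number of nonnegative integers outside $\Delta$. So if $a=\min\Delta$, exactly $-a$ integers above $a$ are missing from $\Delta$.

The semigroup generated by $d$ and $v$ has $c=(d-1)(v-1)/2$ gaps, and therefore $a\ge-c$. The same argument applies to $-1-(\mathbb Z\setminus\Delta)$, and shows that $\Delta$ contains every integer at least $c$. Consequently

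$$\varpi^cK[\![\varpi]\!]\subset\mathcal L\subset\varpi^{-c}K[\![\varpi]\!].$$

Finally, $c\le(d-1)de/2\le dD$. ∎

### 3.3. A compactification

Let $\mathbb V\subset\prod_{i=1}^{d-1}\operatorname{End}(\Lambda^iK^d)\times\mathbb A^{d-1}$ be the closure of the set of points $(P,y)$ with

$$P_i=z_i\Lambda^i\gamma,\qquad y_i=\frac{z_i^2}{z_{i-1}z_{i+1}}\qquad(\gamma\in SL_d,\ z_i\neq0,\ z_0=z_d=1).$$

This is the Vinberg semigroup. On it,

$$\det P_1=y_1^{d-1}y_2^{d-2}\cdots y_{d-1},\qquad \Lambda^iP_1=y_1^{i-1}\cdots y_{i-1}P_i.\tag{3.3}$$

The group $SL_d\times SL_d$ acts by $(A,B)\cdot P=(\Lambda^iA\,P_i\,\Lambda^iB^{-1})_i$, fixing $y$. We write $s\cdot P$ for the infinitesimal action of a pair $s=(\xi',\xi)$ of traceless matrices.

Let $\mathbb V^\circ\subset\mathbb V$ be the open set on which all $P_i$ are nonzero. It contains the points $(\epsilon(y),y)$, where $\epsilon_i(y)$ multiplies the basis vector $e_J$, $|J|=i$, by

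$$\prod_{a=1}^{d-1}y_a^{\min(i,a)-|J\cap[1,a]|}.$$

**Lemma 3.3.**

1. *$\mathbb V^\circ\to\mathbb A^{d-1}$ is smooth, each fiber is the orbit of $\epsilon(y)$, and the vectors $s\cdot P$ span the tangent spaces of the fibers.*
2. *Let $(P,y)$ be a point of $\mathbb V^\circ$ over a field $F\supset K$, with some $y_a=0$. There is a subspace $0\ne V_0\subsetneq F^d$ such that $(0,\xi)\cdot P=0$ whenever $\operatorname{im}\xi\subset V_0\subset\ker\xi$.*

*Proof.* (1) Let $A$ be lower triangular of determinant one and $B$ upper unitriangular. The map $(A,B,y)\mapsto((A,B)\cdot\epsilon(y),y)$ is an isomorphism onto the open subset of $\mathbb V$ where the upper left entries of all $P_i$ are nonzero. Indeed, $A$ and $B$ are recovered by regular formulas from the first columns and rows of the $P_i$. By Gaussian elimination, the two maps are mutually inverse on the dense set $\prod y_a\ne0$. The translates of this open subset cover $\mathbb V^\circ$, because the representations $\Lambda^i$ are irreducible.

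(2) Take $V_0=\{v:P_a(v\wedge w)=0\text{ for all }w\}$. By (1), the assertion can be checked at $P=\epsilon(y)$. There $V_0=\langle e_{a+1},\dots,e_d\rangle$, and $\epsilon_i(y)$ kills $e_J$ unless $|J\cap[1,a]|$ is as large as possible. The action of $\xi$ decreases this number. ∎

Let $\mathcal C$ be the scheme of tuples $(h,P,y,z)$, with $h\in H$, $y\in\mathbb A^{d-1}$ and $z\in\mathbb A^1$, subject to the following conditions:

- $P_i$ is a nonzero section of $\operatorname{End}(\Lambda^iK^d)\otimes\mathcal O(\ell_ip)$;
- $(P,y)$ maps $\mathbb P^1\setminus p$ into $\mathbb V$;
- $P_1$ is a section of $\mathcal A_K(\ell_1p)$, and $P_1\equiv zh\pmod{\mathcal J}$.

The torus $\mathbb G_m^{d-1}$ acts freely, scaling $P_i$ by $c_i$, $z$ by $c_1$, and $y_i$ by $c_i^2/c_{i-1}c_{i+1}$, where $c_0=c_d=1$. The quotient $\overline U$ is a closed subscheme of a vector bundle over the product of $H$ with projective spaces.

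The congruence gives $\det P_1=z^d$. By (3.3), $z\ne0$ if and only if all $y_i\ne0$, and the map $\gamma=P_1/z$ identifies the open set $\{z\ne0\}\subset\overline U$ with $U$.

**Lemma 3.4.** *The closure of $U$ in $\overline U$ is proper over $H$.*

*Proof.* We check the valuative criterion on the dense open set $U$. Let $R$ be a discrete valuation ring and $\gamma\in U(\operatorname{Frac}R)$, with $u(\gamma)=h\in H(R)$. Choose $z_i$ so that the coefficients of $P_i=z_i\Lambda^i\gamma$, as a polynomial in $1/\pi$, generate $R$.

Let $a_1\le\dots\le a_d$ be the valuations of the elementary divisors of $\gamma$ for the Gauss valuation. Then $y_i=z_i^2/z_{i-1}z_{i+1}$ has valuation $a_{i+1}-a_i\ge0$. Also $z=z_1\in R$, since $zh\equiv P_1$. So $(h,P,y,z)\in\mathcal C(R)$. ∎

### 3.4. Local triviality

Fix a remote $h$, and identify $T_hH$ with $\mathfrak h$ by left translation. Choose regular functions $f=(f_1,\dots,f_m)$ on $H_K$ which vanish at $h$, and whose differentials at $h$ form a basis of $W$. View $f$ also as a map on $\mathcal C$, and let $\mathcal C_0$ be its zero fiber.

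**Proposition 3.5.** *At every $c\in\mathcal C(K)$ above $h$, the scheme $\mathcal C$ is étale locally isomorphic to $\mathcal C_0\times\mathbb A^m$, compatibly with the maps to $\mathbb A^m$ and with the function $z$.*

*Proof.* Write $c=(h,P,y,z)$. Choose a point $t_0\ne0,1,\infty$ at which neither $g$ nor any $P_i$ vanishes, and let $Y=\mathbb P^1\setminus t_0$. We deform $c$ by pairs in $\mathcal G\times\mathcal G$ which have poles only at $t_0$. For a section $s=(\xi',\xi)$ of $\mathfrak g\oplus\mathfrak g$, put

$$s\cdot h=h^{-1}\xi'h-\xi\in\mathfrak h .$$

**Step 1: the linear problem.** We claim that every pair $s$ of traceless matrices over $K(t)$ has a decomposition $s=s_1+s_2+s_3$ with

$$s_1\in\mathfrak g(Y)^2,\quad s_1\cdot h\in W^\perp,\qquad s_2\text{ regular at }t_0,\qquad s_3\cdot P=0.\tag{3.4}$$

Let $\mathcal E\subset\mathfrak g\oplus\mathfrak g$ be the subsheaf defined by $s\cdot h=0$. The quotient of the space of all rational pairs by $\mathcal E(Y)+\mathcal E_{t_0}$ is $H^1(\mathbb P^1,\mathcal E)$. If the claim fails, Serre duality gives a nonzero homomorphism $\Theta:\mathcal E\to\omega$ such that $\operatorname{Res}_{t_0}\Theta$ vanishes on all pairs of the types $s_1$ and $s_3$. Write

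$$\Theta(\xi',\xi)=\operatorname{tr}(\eta'\xi')-\operatorname{tr}(\eta\xi),$$

where $\eta,\eta'$ are traceless matrices of rational one-forms. Both are regular at $p$, because $\mathcal E=\mathfrak g\oplus\mathfrak g$ there. We have $\eta\ne0$. Otherwise, since the first projection $\mathcal E\to\mathfrak g$ is surjective, $\eta'$ would contradict (3.2).

The form $\operatorname{tr}(\eta\xi)$ is regular for sections $\xi$ of $\mathfrak g\cap\mathcal J$. So the sum of its residues at the zeros of $tg$ is a functional on $\mathfrak h$. Apply the residue theorem to $s_1=(0,\xi)$, where $\xi\in\mathfrak g(Y)$ lifts an element of $W^\perp$. It shows that this functional vanishes on $W^\perp$, and hence equals $\langle\psi,\cdot\rangle$ for some $\psi\in W$. Then $\eta-\psi\,dt/g$ defines a homomorphism $\mathfrak g\to\omega$, and (3.2) gives

$$\eta=\psi\,dt/g,\qquad 0\ne\psi\in W.$$

The pairs $s_3$ form a vector space over $K(t)$, so $\Theta$ itself vanishes on them. There are two cases.

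- If $z=0$, then some $y_a=0$. By Lemma 3.3(2), $\psi$ is orthogonal to all $\xi$ with $\operatorname{im}\xi\subset V_0\subset\ker\xi$. Hence $\psi$ preserves $V_0$, contrary to Lemma 3.2(1).
- If $z\ne0$, put $\gamma=P_1/z$. The pairs $(\gamma\xi\gamma^{-1},\xi)$ annihilate $P$, so $\eta'=\gamma\eta\gamma^{-1}$. Thus $\gamma\psi\gamma^{-1}$ is regular at $p$. By Lemma 3.2(2), $\gamma$ is short, contrary to Lemma 3.1.

This proves the claim.

**Step 2: formal lifting.** Let $(R,\mathfrak m)$ be a complete Noetherian local $K$-algebra with residue field $K$, and let $I\subset\mathfrak m$ be an ideal. Let $\tilde c=(\tilde h,\tilde P,\tilde y,\tilde z)\in\mathcal C(R)$ reduce to $c$, and let $a\in R^m$ satisfy $a\equiv f(\tilde c)\pmod I$. We show that there is $c'\in\mathcal C(R)$ with

$$c'\equiv\tilde c\pmod I,\qquad f(c')=a,\qquad z(c')=\tilde z.$$

Put $I_n=\mathfrak m^nI$. We construct compatible sections $A,B$ of $\mathcal G$ over $Y\times\operatorname{Spec}R/I_n$, starting from $A=B=1$ for $n=0$. We require that $(A,B)\cdot\tilde P$ be regular at $t_0$ and that $f(A\tilde hB^{-1})=a$. The tuple

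$$\big(A\tilde hB^{-1},\ (A,B)\cdot\tilde P,\ \tilde y,\ \tilde z\big)$$

is then a point of $\mathcal C(R/I_n)$, since the action preserves each defining condition. The limit of these points is $c'$.

Given $A,B$ modulo $I_n$, lift them modulo $I_{n+1}$. This is possible because $\mathcal G$ is smooth and $Y$ is affine. The map $\mathfrak g(Y)\to\mathfrak h\to K^m$ is onto, so we can alter the lift of $B$ to obtain $f(A\tilde hB^{-1})=a$.

Put $P'=(A,B)\cdot\tilde P$. Modulo $I_n$, it maps a neighborhood of $t_0$ into $\mathbb V^\circ$. By Lemma 3.3(1), this map has a lift $P''$ modulo $I_{n+1}$, regular at $t_0$ and with the same $\tilde y$. By the same lemma, $P'-P''=s\cdot P$ for a rational pair $s$ with coefficients in $I_n/I_{n+1}$.

Decompose $s$ as in (3.4), and multiply $(A,B)$ on the left by $1-s_1$. The value of $f$ is unchanged, since $s_1\cdot h\in W^\perp$. The new $P'$ is $P''+s_2\cdot P$, which is regular at $t_0$. This completes the induction.

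**Step 3: algebraization.** Let $R_1$ and $R_2$ be the complete local rings of $\mathcal C$ at $c$ and of $\mathcal C_0\times\mathbb A^m$ at $(c,0)$. Apply Step 2 to the tautological point over $R_1$, with $I=(f)$ and $a=0$. Apply it again to the tautological point of $\mathcal C_0$ over $R_2$, with $a$ the coordinates of $\mathbb A^m$ and $I=(a)$.

We obtain homomorphisms $R_2\to R_1$ and $R_1\to R_2$. They respect $z$ and the coordinates of $\mathbb A^m$, and are the identity modulo those coordinates. Hence both are surjective. A surjective endomorphism of a Noetherian ring is bijective, so both are isomorphisms.

By Artin approximation [Art69, Cor. 2.6], schemes of finite type over $\mathbb A^m\times\mathbb A^1$ with isomorphic complete local rings over this base have a common étale neighborhood. ∎

### 3.5. Stalks and weights

Fix a prime $l\nmid q$ and an isomorphism $\overline{\mathbb Q}_l\cong\mathbb C$. Let $\mathcal K=Ru_!\overline{\mathbb Q}_l$. By a *constituent* of a complex we mean a simple subquotient of one of its perverse cohomology sheaves.

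**Proposition 3.6.** *If $h$ is remote, then every constituent $\rho$ of $\mathcal K$ satisfies $\mathcal H^i(\rho)_h=0$ for $i>-m$.*

*Proof.* We may work over $K$. Let $\mathcal F$ be the extension by zero of $\overline{\mathbb Q}_l$ from $U$ to $\overline U$. A constant family is universally locally acyclic [SGA4½, Th. finitude, 2.16], and $\mathcal C\to\overline U$ is smooth and surjective. So by Proposition 3.5, $f$ is universally locally acyclic for $\mathcal F$ near the fiber over $h$. By Lemma 3.4, this holds on all of $\overline U$ after we replace $H$ by a neighborhood of $h$.

Put $H_i=\{f_1=\dots=f_i=0\}$. Vanishing cycles commute with proper pushforward, so $\mathcal K|_{H_i}$ has no vanishing cycles for $f_{i+1}:H_i\to\mathbb A^1$ at $0$.

By Gabber's theorem, the nearby and vanishing cycle functors, shifted by $-1$, are exact for the perverse $t$-structure [Ill94, Cor. 4.5, 4.6]. Hence no constituent $\sigma$ of $\mathcal K|_{H_i}$ has vanishing cycles. It follows that $\sigma|_{H_{i+1}}[-1]$ is perverse, and that its constituents are among those of $\mathcal K|_{H_{i+1}}$.

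By induction, $\rho|_{H_m}[-m]$ is perverse. Its stalks therefore vanish in positive degrees. ∎

Over $k$, the constituents of $\mathcal K$ are pure [Del80; BBD82, 5.3.4]. If $\rho$ is pure of weight $w$, then $\mathcal H^i(\rho)$ has weights at most $w+i$. We write $t_{\rho,j}$ for its trace function on $H(k_j)$. The following is a form of the usual orthogonality relations (cf. [Kat05, Ch. 1]).

**Lemma 3.7.** *Let $t_j=\sum_\rho c_\rho t_{\rho,j}$ be a finite combination, with nonzero complex coefficients, of trace functions of nonisomorphic simple pure perverse sheaves on $H$. If $\sum_{H(k_j)}|t_j|^2=O(q^{jw})$, then every $\rho$ has weight at most $w$.*

*Proof.* Normalize $t_{\rho,j}$ by the factor $q^{-jw_\rho/2}$, where $w_\rho$ is the weight. Each $\rho$ is the middle extension of an irreducible lisse sheaf on a smooth open subset of its support. By the support conditions for a middle extension, the normalized function has $\ell^2$-norm $O(1)$, and has norm $o(1)$ off any dense open subset of the support. In particular, sheaves with different supports are asymptotically orthogonal.

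For equal supports, apply the trace formula and Deligne's theorem. Up to $o(1)$, the inner product is a sum of $j$-th powers of numbers of modulus one, coming from the top cohomology of the tensor product of one lisse sheaf with the dual of the other. By Schur's lemma, the number $1$ occurs once if the sheaves are isomorphic, and does not occur otherwise. So the Cesàro mean of the inner product over $j$ is $1$ or $0$ accordingly.

If $w_0$ is the largest weight, the Cesàro mean of $q^{-jw_0}\sum|t_j|^2$ is therefore $\sum_{w_\rho=w_0}|c_\rho|^2>0$. Hence $w_0\le w$. ∎

*Proof of Theorem 2.2.* Put $h=(x,1)$, so that all $\zeta h$ are remote. Consider the functions

$$F_j=|H(k_j)|\,(\nu_j-\bar\nu_j)=|H(k_j)|\,\nu_j-|Z|\,|U(k_j)|.$$

By the trace formula, $F_j$ is a fixed integral combination of trace functions of simple pure perverse sheaves. These are twists, by characters of Frobenius, of the constituents of the $\zeta^*\mathcal K$ and of $\overline{\mathbb Q}_l[\dim H]$. By Proposition 3.6, their stalks at $h$ all vanish in degrees greater than $-m$.

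Let $t_j=F_j$ for $j\equiv1\pmod M$, and $t_j=0$ otherwise. Then $t_j$ is a complex combination of the same trace functions, twisted by $M$-th roots of unity. After collecting isomorphic terms, (3.1) and Lemma 3.7 show that the remaining sheaves have weight at most $2\dim H+n_\lambda+d-1$. Evaluating at $h$ gives

$$F_j(h)=O(Q^j)\quad(j\equiv1\bmod M),\qquad Q=q^{\dim H+(n_\lambda+d-1-m)/2}.\tag{3.5}$$

It remains to make the constant uniform. The trace formula, applied to $U$ and to the varieties $H\times u^{-1}(\zeta h)$, gives

$$F_j(h)=\sum_{i=1}^b\pm\beta_i^j,$$

where $b$ is the sum of the compactly supported Betti numbers of these varieties, with $U$ counted $|Z|$ times.

A closed subvariety of $\mathbb A^n$ defined by equations of degree at most $d$ has Betti sum at most $3(24d+12)^n$ [WZ25, §1.1]; bounds of this shape go back to Katz [Kat01]. Our varieties are of this form with $n\le C(\lambda_1+D)$. So $b\le C^{\lambda_1+D}$.

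Now group the $\beta_i$ according to the value of $\beta_i^M$. By (3.5), the series $\sum_{r\ge0}F_{1+rM}(h)s^r$ has no pole in $|s|<Q^{-M}$. Hence each group with $|\beta_i|>Q$ contributes zero to $F_1(h)$, and $|F_1(h)|\le bQ$. Dividing by $|H(k)|\ge C^{-D}q^{\dim H}$ proves the theorem. ∎

## 4. Combinatorial distance

### 4.1. The upper bound

*Proof of Theorem 1.1.* Put $a=\lfloor d/2\rfloor$ and $N=d^2-1$. For a positive multiple $R$ of $d$, let $\lambda$ have $a$ entries equal to $(d-a)R/d$ and $d-a$ entries equal to $-aR/d$. Then $n_\lambda=\lfloor d^2/4\rfloor R$, and every element of $B_\lambda$ moves $o$ by at most $R$. By (2.1), $\bar\nu\ge q^{n_\lambda-ND}$.

Let $x\in X^+$ be at distance greater than $2D$ from $o$. By Theorem 2.2, $\nu(x)>0$ as soon as

$$\lfloor d^2/4\rfloor R>2ND-m+d-1+2(R+D)\log_qC.$$

Since $m\ge\theta_dND-2d$, for $q$ large in terms of $d$ this holds for some

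$$R\le\Big(2-\theta_d+\frac{C}{\log q}\Big)\frac{ND}{\lfloor d^2/4\rfloor}+C.$$

The right-hand side also exceeds $2D$, so it bounds the distance from $o$ to every vertex of $X^+$. One more step reaches every vertex of $X$. Finally, (2.1) gives $ND\le(1+C/\log q)\log_q|X|$ for large $q$, and $X$ is vertex-transitive. ∎

### 4.2. The lower bound

The hypotheses of Theorem 1.2 hold when $g$ is irreducible and $1-t$ has order $d$ modulo $d$-th powers in $(k[t]/g)^\times$. By Chebotarev's theorem there are infinitely many such $g$.

*Proof of Theorem 1.2.* Here $Z\subset k$, $\Gamma(g)\subset\Gamma^+$, and $\log_q|X|\le(d^2-1)D$. Take $\alpha\in T(k)\setminus k$, and let $x\in X^+$ be its reduction modulo $g$. A shortest path from $o$ to $x$ lifts to a path from $o$ to $\gamma o$, where $\gamma\in\Gamma^+$ and $\gamma\equiv\zeta\alpha\pmod g$ for some $\zeta\in Z$. If $\mu$ is the position of $\gamma$, the path has length $\mu_1-\mu_d$.

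The element $w=(\zeta\alpha)^{-1}\gamma$ has norm one and has the same position as $\gamma$. It is congruent to $1$ modulo $g$, but not modulo $\tau$. As we are in a division algebra, $\det(w-1)$ is a nonzero function. It is divisible by $g^d$ and regular away from $p$. Comparing its zeros with its pole at $p$ gives

$$dD\le\max_i(\mu_1+\dots+\mu_i)\le\frac{\lfloor d^2/4\rfloor}{d}(\mu_1-\mu_d).\tag{4.1}$$

This is the first assertion.

For $d=3$, the first inequality in (4.1) says that $\max(\mu_1,-\mu_3)\ge3D$. Choose $\alpha$ so that neither $\alpha$ nor $\alpha^{-1}$ has trace in $3Z$. This excludes at most $18q$ of the $q^2+q+1$ elements of $T(k)$, so it is possible for $q\ge19$.

The functions $\operatorname{tr}(w^{\pm1})-3$ then do not vanish at $t=0$. They are divisible by $g^2$, because $w\equiv1\pmod g$ and $\det w=1$. Hence $\min(\mu_1,-\mu_3)\ge2D$, and

$$\mu_1-\mu_3\ge5D\ge\tfrac54L(X).\qquad∎$$
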